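\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{bbm}
\usepackage{esint}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\St}[1]{\textup{(S}$_{#1}$\textup{)}}
\newcommand{\Lt}[1]{\textup{(L}$_{#1}$\textup{)}}
\newcommand{\Tt}[1]{\textup{(T}$_{#1}$\textup{)}}

\begin{document}

\title[On side lengths of generalized corners]{On side lengths of generalized corners in the optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


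\begin{abstract}
Let $k\geq3$ and let $1<p<\infty$ be different from the integers smaller than $k$. We prove that every measurable subset of $(\R^d)^{k-1}$ of positive upper Banach density contains $k$-element corners of all sufficiently large $\ell^p$ side lengths. This holds for every $d\geq2$, which is optimal, unless $p$ belongs to an explicit finite set of non-integer fractions depending on $k$. For those exponents we need $d\geq3+\log_2k$. The main ingredient is a smoothing inequality for corner forms of arbitrary order along analytic curves in the plane. It is proved by an induction on the order, together with a regularity theory for rough solutions of a linear functional equation.
\end{abstract}

\maketitle

\section{Introduction}
For a measurable set $A\subseteq\R^d$ let
\[
\overline{\delta}(A):=\limsup_{N\to\infty}\sup_{x\in\R^d}N^{-d}\,\big|A\cap(x+[0,N]^d)\big|
\]
be its \emph{upper Banach density}. When $d\geq2$, positivity of this number forces all large distances to occur between points of $A$; see \cite{Bou86}, \cite{FM86}, \cite{FKW90}. Bourgain \cite{Bou86} noticed that Euclidean gaps of three-term progressions do not behave in this way. Cook, Magyar, and Pramanik \cite{CMP17} found that $\ell^p$ gaps do, provided that $1<p<\infty$, $p\neq2$, and the dimension is high enough.

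A \emph{$k$-element corner with side} $s\in\R^d$ is a configuration
\[
x,\ x+se_1,\ \ldots,\ x+se_{k-1}
\]
in $(\R^d)^{k-1}$, where $se_j$ has $s$ in the $j$-th block and zeros elsewhere. Durcik, Kova\v{c}, and Rimani\'{c} treated the first nontrivial case.

\begin{theorem}[from \cite{DKR18}]\label{thm:old}
Let $1<p<\infty$, $p\neq2$, and let $d$ be sufficiently large in terms of $p$. If $A\subseteq(\R^d)^2$ and $\overline{\delta}(A)>0$, then every sufficiently large number is the $\ell^p$-norm of the side of a $3$-element corner in $A$.
\end{theorem}

These two papers raise two problems: to find the least admissible dimension, and to pass to an arbitrary $k$. It is shown in them that the exponents $p=1,\ldots,k-1$ and $p=\infty$ have to be excluded, and the statement is clearly false for $d=1$. For general $k$ and high dimensions, Durcik and Kova\v{c} \cite{DK22} proved that the $\ell^p$ gaps of progressions in a positive measure subset of the unit cube fill some interval. Our main result addresses both problems.

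\begin{theorem}\label{thm:main}
Let $k\geq3$, $d\geq2$, and $p\in(1,\infty)\setminus\{2,\ldots,k-1\}$. If $p=a/b$ in lowest terms with $2\leq b<a\leq2k-4$, assume also that $d\geq3+\log_2k$. Then for every measurable $A\subseteq(\R^d)^{k-1}$ with $\overline{\delta}(A)>0$ there is $\lambda_0$ such that, for each $\lambda\geq\lambda_0$, the set $A$ contains a $k$-element corner whose side satisfies $\|s\|_{\ell^p}=\lambda$.
\end{theorem}

Thus the optimal dimension is $2$ for every admissible integer exponent, every irrational exponent, and all but finitely many of the others, however large $k$ is. We do not determine it for the remaining fractions; see Section~\ref{sec:remarks}. Pulling a set back by the map $x\mapsto x_1+2x_2+\cdots+(k-1)x_{k-1}$ gives the same theorem for $k$-term progressions in $\R^d$.

Theorem~\ref{thm:main} is a consequence of a statement about curves. Let $\gamma$ be a real-analytic curve in $\R^2$, defined on an open interval and parametrized by arc length. We call it \emph{$n$-resonant} if $\Xi(\gamma(t))\cdot\gamma'(t)\equiv0$ for some nonzero map of the form
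\begin{equation}\label{eq:exppoly}
\Xi(s)=\sum_ie^{\alpha_i\cdot s}Q_i(s),\qquad\sum_i(1+\deg Q_i)\leq n,
\end{equation}
where the $\alpha_i\in\C^2$ are distinct and the $Q_i$ are $\C^2$-valued polynomials. For example, lines are $1$-resonant and circles are $2$-resonant.

\begin{theorem}\label{thm:curves}
Suppose that $\gamma$ is not $(k-1)$-resonant and that $\iota\colon\R^2\to\R^d$ is linear and injective. If $A\subseteq(\R^d)^{k-1}$ and $\overline{\delta}(A)>0$, then for every sufficiently large $\lambda$ the set $A$ contains a $k$-element corner with side $\lambda\,\iota(\gamma(t))$ for some $t$.
\end{theorem}

Almost all of the work goes into the following smoothing inequality.

\begin{theorem}\label{thm:smoothing}
Suppose that $\gamma$ is not $(k-1)$-resonant and that $I$ is a compact interval of parameters avoiding a certain discrete set. For measurable functions $f_j$ on $(\R^2)^{k-1}$ with $|f_j|\leq1$ put
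\[
\mathcal{N}(u):=\int_I\int_{[0,1]^{2(k-1)}}f_0(x)\prod_{j=1}^{k-1}f_j\big(x+(\gamma(t)+u)e_j\big)\,dx\,dt.
\]
Then $|\mathcal{N}(u)-\mathcal{N}(0)|\leq C\exp(-(\log(1/|u|))^c)$ for all $u\in\R^2$ with $0<|u|\leq1/2$. The constants $C,c>0$ depend only on $\gamma$, $I$, and $k$.
\end{theorem}

In \cite{CMP17}, \cite{DKR18}, and \cite{DK22} this role is played by a bound on a Gowers norm of the mollified surface measure, and it is that bound which requires a high dimension. Smoothing inequalities along curves are known when different functions are translated by essentially different amounts, for instance by polynomials of distinct degrees \cite{CDR21}, \cite{KMPWW}. In Theorem~\ref{thm:smoothing} all functions are translated by the same curve in independent directions. The closest results of that kind we know of are discrete and concern three-point corners \cite{KKL}, \cite{FK25}.

The proof is an induction on the order. A failure of smoothing produces local frequencies that are normal to the curve. By smoothing of lower order, these frequencies form a sum $\xi$ of functions each of which omits one variable, so $\xi$ is a rough solution of $\gamma'\cdot\xi=0$. We raise its regularity by a fixed amount at a time, until it is locally a polynomial and resonance appears. Passing from an oscillatory problem to a sublevel set problem follows Christ \cite{Chr20} and \cite{CDR21}. We also use Bergelson's PET induction \cite{Ber87}, degree lowering in the spirit of Peluse \cite{Pel19}, the symmetry argument of Green and Tao \cite{GT08}, and an iteration modelled on Campanato's approach to elliptic regularity.

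Section~\ref{sec:analytic} sets up the induction and proves two of its three steps. The third occupies Section~\ref{sec:regularity}. Theorems~\ref{thm:curves} and \ref{thm:main} are deduced in Section~\ref{sec:comb}, and Section~\ref{sec:remarks} describes the limits of the method.

\section{The analytical part: Proof of Theorem~\ref{thm:smoothing}}\label{sec:analytic}
Write $e(y):=e^{2\pi iy}$, $\Delta_wf(z):=f(z+w)-f(z)$, and $\theta=\theta(t):=\gamma'(t)$, and let $\nu=\nu(t)$ be the unit normal. For $x=(x_1,\ldots,x_n)$ with $x_j$ in $\R^2$ or $\T^2$, the \emph{$j$-th face} $x_{\hat\jmath}$ is obtained by deleting $x_j$. A function $\xi(x)=\sum_ja_j(x_{\hat\jmath})$ is called \emph{additive}, and the $a_j$ are its \emph{terms}. Nonresonance enters only through the next lemma.

\begin{lemma}\label{lem:jets}
Suppose that $n\geq2$ and $\gamma$ is not $n$-resonant. There is $m_0$ such that for all smooth additive $\xi\colon(\R^2)^n\to\R^2$ and all $g$ in the subspace $\sum_jg_j=0$ we have
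\[
|\xi(g+\gamma(t)e_1)|\leq C\max_{|\alpha|\leq m_0}\big|\partial_{(g,t)}^\alpha\big(\theta(t)\cdot\xi(g+\gamma(t)e_1)\big)\big|,
\]
locally uniformly for $t$ outside a discrete set.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:jets}]
Let $D_j=(D_{j,1},D_{j,2})$ be the gradient in $x_j$. Let $\mathcal{S}$ be the ring of complex polynomials in these operators modulo all products $D_{1,a_1}\cdots D_{n,a_n}$, which annihilate additive functions. Let $\mathcal{R}$ be the subring generated by the components of all $D_j-D_1$; these are the derivatives in $g$. The relation $\prod_j(D_{1,a}+(D_{j,a}-D_{1,a}))=0$ shows that $\mathcal{S}$ is a finitely generated $\mathcal{R}$-module. The $i$-th derivative of $\theta\cdot\xi$ in $t$ is given by an element $\rho_i(t)\in\mathcal{S}^2$.

We claim that for each $t_0$ the elements $\rho_i(t_0)$ generate $\mathcal{S}^2$ over $\mathcal{R}$. Otherwise the Nullstellensatz gives a nonzero linear functional $\lambda$ on $\mathcal{S}^2$ which kills all of them and on which $D_j-D_1$ acts as some $\beta_j\in\C^2$. The nonzero formal power series $\Xi(s):=(\lambda(e^{s\cdot D_1},0),\lambda(0,e^{s\cdot D_1}))$ is annihilated by all operators $\prod_j(\partial_{a_j}+\beta_{j,a_j})$, so it has the form \eqref{eq:exppoly}. Also, $\theta(t)\cdot\Xi(\gamma(t)-\gamma(t_0))$ vanishes to infinite order at $t_0$. This is a resonance, which proves the claim.

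For some $m_0$ and uncountably many $t_0$, the two basis vectors of $\mathcal{S}^2$ are therefore linear combinations of derivatives of order at most $m_0$. This is a finite linear system with analytic coefficients. Its ranks are constant outside a discrete set, where it has locally bounded solutions.
\end{proof}

Fix $I$ on which the curvature does not vanish and Lemma~\ref{lem:jets} holds for $2\leq n\leq k-1$. For an interval $J\subseteq I$ let $\mu_J$ be the law of $(x,t)$, where $t$ is uniform in $J$ and $x$ is uniform on
\[
\{x\in(\T^2)^n:x_1+\cdots+x_n=\gamma(t)\}.
\]
For $n\geq2$ each face is uniformly distributed and independent of $t$. Conditioning on $x_1$ gives a translate of the same measure in $n-1$ variables.

Let $\cC_n$ consist of all averages of products $\prod_jg_j(x_{\hat\jmath})$ with $|g_j|\leq1$. This class is closed under multiplication. The tent function $\chi(y):=\prod_i(1-|y_i|)_+$ is an average of characters, so $\chi(Z)\in\cC_n$ for every additive $Z$. A \emph{family} $G(z,x)$ is an average of such products in which the $g_j$ also depend measurably on $z\in\R^2$. We set
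\[
M_RG(z):=\fint_{-R}^RG(z+h\theta(t),x)\,dh .
\]
Consider the following statements. In each of them it is asserted that there is a constant $C$ such that the inequality holds for all $J\subseteq I$ of length $\ell\leq1/2$ and all $0<\delta<1/2$, with
\[
\sigma:=\ell^C\exp\big(-(\log(2/\delta))^C\big).
\]
\begin{itemize}
\item[\St{n}] If $G\in\cC_n$ and $|u|\leq\sigma$, then $|\int(G(x+ue_1)-G(x))\,d\mu_J|\leq\delta$.
\item[\Lt{n}] If $G$ is a family and $|w|\leq\sigma R$, then $\int\fint_{|z|\leq R}|M_RG(z+w)-M_RG(z)|\,dz\,d\mu_J\leq\delta$.
\item[\Tt{n}] If $\xi$ is additive and $\R^2$-valued, then $\mu_J\{1\leq|\xi|\leq2,\ |\theta\cdot\xi|\leq\sigma\}\leq\delta$.
\end{itemize}
The polynomial dependence on $\ell$ is essential. It lets us \emph{freeze} $t$, that is, cut $J$ into very short intervals on which functions of $t$ are nearly constant.

\begin{proposition}\label{prop:induction}
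Let $n\leq k-1$.
\begin{itemize}
\item[(a)] \St{n} and \Tt{n} imply \Lt{n}.
\item[(b)] \St{n} and \Lt{n} imply \St{n+1}.
\item[(c)] If $n\geq2$, then \St{n}, \Lt{n-1}, and \Tt{n-1} imply \Tt{n}.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
In one variable, additive functions and elements of $\cC_1$ are constant. Hence \St{1} is trivial and \Tt{1} follows from the curvature assumption. Proposition~\ref{prop:induction} now gives \St{k}. After a dilation and a partition into small cubes we can regard the $f_j$ as functions on a torus. The substitution $y_j=-x_j$ for $j<k$ and $y_k=s+\sum_{j<k}x_j$ turns $f_0(x)\prod_jf_j(x+se_j)$ into an element of $\cC_k$, with $\sum_jy_j=s$.
\end{proof}

We prove the three implications by contradiction, with the following conventions. If a statement fails for every $C$, there is a sequence of counterexamples and a parameter $\eps\to0$, at most equal to $\sigma$, such that
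\[
\ell=\eps^{o(1)},\qquad\log(2/\delta)=(\log(1/\eps))^{o(1)}.
\]
All objects depend on the member of this sequence, and we pass to subsequences freely. A quantity is \emph{large} if it is at least $\exp(-(\log(1/\eps))^{o(1)})$, and \emph{moderate} if it is at most the reciprocal of a large one. It is \emph{negligible} if it is not large along any subsequence. ``For many'' means for a set of large probability. We write $X\lesssim Y$ for $X\leq\eps^{-o(1)}Y$, which is weaker than a bound by a moderate multiple. Degrees of polynomials stay bounded along the sequence. If $\ell=\eps^{o(1)}$ and $\delta$ is large, then $\sigma=\eps^{o(1)}$. So statements already proved can be applied with an error $\delta$ below any fixed power of the large quantities at hand.

Three elementary operations will be used without comment. First, from a large set we may discard the fibers on which its density is too small. Second, by H\"older's inequality we may take boundedly many independent copies of a variable. Third, by the Remez inequality a polynomial which is $\lesssim\tau$ on a large subset of a cube is $\lesssim\tau$ on any bounded dilate of the cube. In particular, when interpolating at random nodes we may assume that the Lagrange polynomials are moderate.

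An \emph{$H$-cell} is a square of the dyadic grid with side $H$; scales are rounded to powers of two. To \emph{refine} a large set $E$ means to pass to a subinterval $J'\subseteq J$ of length $\eps^{o(1)}$ and to a subset of $E$ which is large for $\mu_{J'}$. Let $[x_j]$ be the corner of the $\rho$-cell of $x_j$, where $\rho=\eps^{o(1)}$. On an interval of length $\rho$ the sum $\sum_j[x_j]$ takes $O(1)$ values, so after refining it equals a constant $c$ on $E$. Substituting
\begin{equation}\label{eq:subst}
[x_j]=c-\sum_{i\neq j}[x_i]
\end{equation}
then turns any function of $x_{\hat\jmath}$ and $[x_j]$ into a function of $x_{\hat\jmath}$. Given maps $y_j\colon\T^2\to\T^2$ and $\omega\subseteq\{1,\ldots,n\}$, let $x^\omega$ be $x$ with $x_j$ replaced by $y_j(x_j)$ for all $j\in\omega$.

\begin{lemma}\label{lem:doubling}
Assume \St{n} and let $E$ be a large set.
\begin{itemize}
\item[(a)] Let $\Phi\in\cC_n$ be nonnegative, and large on $E$. After refining $E$, there are maps $y_j$, constant on cells of side $\eps^{o(1)}$, such that $\Phi(x^\omega)$ is large on $E$ for every $\omega$.
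\item[(b)] Let $G(z,x)$ be a family with $z\in\T^2$. Suppose that on $E$ the Fourier coefficient of $G(\cdot,x)$ at some $\zeta(x,t)\in\Z^2$ is large. After refining $E$, the function $\zeta$ agrees on $E$ with an additive function.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:doubling}]
Fix an index $m$ and write $x(w)$ for $x$ with $x_m$ replaced by $w$. Put
\[
w:=x_m+\gamma(t')-\gamma(t)+u,
\]
where $t'$ is uniform in $J$ and $u$ is uniform in a disc of radius $\rho=\eps^{o(1)}$. Take cells and intervals whose size is a sufficiently small large multiple of $\rho$. On such an interval, with endpoint $t_0$, the law of $w$ is close in total variation to that of $[x_m]+\gamma(t')-\gamma(t_0)+u$. We can then fix the interval, $t'$, and $u$. Thus any property which holds for many $(x,t,w)$ holds, after refining, with $w=y_m(x_m)$.

(a) Let $\pi(x_{\hat m})$ be the conditional probability of $E$ given the $m$-th face. The mean of $\one_E(x,t)\Phi(x(w))$ equals the mean of $\pi(x_{\hat m})\Phi(x+ue_m)$. This is large for $u=0$, and by \St{n} it stays large for a suitable $\rho$. So we obtain $y_m$. The function $\Phi(x)\Phi(x^{\{m\}})$ belongs to $\cC_n$, and we continue with the next index.

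(b) A bounded function is an average of unimodular ones, so we may assume that $G=\prod_{j\leq m}g_j(z,x_{\hat\jmath})$ with $|g_j|=1$ and $m=n$. Let $\widehat G(\zeta,x)$ denote the Fourier coefficients and put $U_{x,\zeta}(z):=G(z,x)e(-\zeta\cdot z)$. The kernel
\begin{align*}
K_x(z,z')&:=\sum_\zeta|\widehat G(\zeta,x)|^2U_{x,\zeta}(z)\overline{U_{x,\zeta}(z')}\\
&\phantom{:}=G(z,x)\overline{G(z',x)}\int G(a+z',x)\overline{G(a+z,x)}\,da
\end{align*}
belongs to $\cC_n$ for fixed $z,z'$. On $E$ the functions $U:=U_{x,\zeta(x,t)}$ all correlate with the constant $1$. By the Cauchy--Schwarz inequality, many pairs of them with the same $m$-th face correlate with each other. Hence, for $u=0$, the mean of $\one_E\langle K_{x(w)}U,U\rangle$ is large. The conditional expectation of $\one_EU(z')\overline{U(z)}$ given $x_{\hat m}$ is a bounded function of that face. Applying \St{n} for each $z,z'$, we see that the mean stays large for a suitable $\rho$.

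By Parseval's identity, for many $(x,t,w)$ there is therefore $\zeta'$ such that both $\widehat G(\zeta',x(w))$ and the Fourier coefficient of $G(\cdot,x)\overline{G(\cdot,x(w))}$ at $\zeta-\zeta'$ are large. There are moderately many candidates for $\zeta'$, so we may take it to be a function of $x(w)$. Now set $w=y_m(x_m)$. The new family $G(z,x)\overline{G(z,x^{\{m\}})}$ has only the factors with $j<m$, and $\zeta'$ depends on $x_{\hat m}$ and $[x_m]$ only. Repeat with $m-1$. After $n$ steps the family is $1$ and the remaining frequency is $0$. Finally, apply \eqref{eq:subst}.
\end{proof}

A \emph{Lipschitz family} is a bounded multiple of a family, with a bounded Lipschitz constant in $z$. In the next two lemmas we assume \St{n} and \Tt{n}.

\begin{lemma}\label{lem:normal}
Let $G$ be a Lipschitz family, $Q$ a square of side $\rho\in[1,\eps^{-O(1)}]$, and $c>0$. It is impossible that for many $(x,t)$ there is a real $\zeta$ with $|\zeta|\geq\eps^{-c}/\rho$ for which $|\fint_QG(z,x)e(-\zeta\nu(t)\cdot z)\,dz|$ is large.
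\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
The Lipschitz condition gives $|\zeta|\lesssim1$. Regard $Q$ as a torus and approximate the exponential in $\textup{L}^1(Q)$ by a Fej\'er mean. This produces a large Fourier coefficient at a point of $\rho^{-1}\Z^2$ within distance $\lesssim1/\rho$ of $\zeta\nu$. By Lemma~\ref{lem:doubling}(b), after refining, this point is an additive function $\xi$. It satisfies $|\theta\cdot\xi|\lesssim\eps^c|\xi|$, and $|\xi|$ lies in one of $O(\log(1/\eps))$ dyadic ranges. This contradicts \Tt{n}.
\end{proof}

Let $R$ be a fixed positive power of $1/\eps$. For a function $F$ on $\R^2$ let $\|F\|_r$ be the supremum of the Gowers $\textup{U}^r$-norms of
\begin{equation}\label{eq:ridge}
y\mapsto\one_{I''}(y)\,\frac1R\int_{I'}F(h\theta+y\nu)\,dh
\end{equation}
over intervals $I',I''$ inside a fixed multiple of $[-R,R]$. Here $y$ is measured in units of $R$. Let $\varphi_\rho$ be a smooth radial probability density at scale $\rho$, with compact support.

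\begin{lemma}\label{lem:descent}
For $r\geq1$, $0<a<1$, and every Lipschitz family $G$, the integral $\int\|G-G*\varphi_{R^a}\|_r\,d\mu_J$ is negligible.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
For $r=1$ the integrand is $O(R^{a-1})$. Let $r\geq2$ and $F:=G-G*\varphi_{R^a}$. Suppose that for many $(x,t)$ some function $b$ of the form \eqref{eq:ridge} has a large $\textup{U}^r$-norm. Then $b_l:=b\,\overline{b(\cdot+l)}$ has a large $\textup{U}^{r-1}$-norm for many $l=O(R)$.

The function $b_l$ is an average, over $h'=O(R)$, of functions of the form \eqref{eq:ridge} built from the Lipschitz families $F\,\overline{F(\cdot+v)}$ with $v=h'\theta+l\nu$. The law of $v$ is dominated by the uniform law on a fixed disc. Choose $a<a''<a'<1$. By the induction hypothesis we may convolve these families with $\varphi_{R^{a'}}$. Up to a negligible error, this replaces $b_l$ by $\kappa*b_l$, where $\kappa$ is the marginal of $\varphi_{R^{a'}}$. Hence $R^{-2}\iint|\kappa*b_l(y)|^2\,dy\,dl$ is large. By Plancherel's theorem,
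\[
\int|\kappa*b_l(y)|^2\,dl\leq\|b\|_{\textup{L}^2}^2\sup_\zeta\Big|\int\kappa(y-y')b(y')e(-\zeta y')\,dy'\Big|^2,
\]
so the supremum is large for many $y=O(R)$.

Insert the definition of $b$ and cut the plane into a fixed grid of squares whose side is a sufficiently small large multiple of $R^{a'}$. We find that, on many of the squares within distance $O(R)$ of the origin, $F$ has a large Fourier coefficient at a frequency $\zeta\nu$. One fixed square works for many $(x,t)$. The cancellation of $F$ forces $|\zeta|\geq R^{-a''}$, contrary to Lemma~\ref{lem:normal}.
\end{proof}

We also need the following form of PET induction \cite{Ber87}.

\begin{lemma}\label{lem:pet}
Let $X$ be a torus, let $z$ range over a probability space, and let $P_1,\ldots,P_n$ be polynomial maps of bounded degree from $\R$ to the universal cover of $X$. Let $W$ and $f_j$ be bounded, with $W$ supported on $t\in J'$. Suppose that $W(g,t,z)\prod_jf_j(g+P_j(t),z)$ has a large mean over $g\in X$, $t\in J'$, and $z$. Then so does a product of boundedly many functions $W(g+Q_i(t),t+h_i,z)$ or their conjugates. Here the $Q_i$ are polynomials, $h_0=0$, and $|h_i|/|J'|$ is large for $i\neq0$.
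\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pet}]
Translate $g$ by $-P(t)$, where $P$ is one of the $P_j$ of least degree. Apply the Cauchy--Schwarz inequality in $(g,z)$ to remove all $f_j$ whose polynomial is now constant. The other factors get duplicated at $t$ and $t+h$. Fix $h$ so that the mean stays large and all shifts created so far are separated as required. Then repeat.

For each degree, count the distinct leading coefficients of that degree, and order these lists of counts lexicographically from the top degree. Duplication does not change the list, while subtracting a nonconstant $P$ lowers it. The number of polynomials at most doubles in each step. By K\"onig's lemma the process removes all $f_j$ after a bounded number of steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induction}(a)]
Let $\psi$ be a Schwartz function with Fourier support in an annulus. It is enough to prove, for all families $G$, that
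\begin{equation}\label{eq:band}
\int\fint_{|z|\leq R}|M_R(G*\psi)(z)|\,dz\,d\mu_J\leq\delta\quad\text{whenever }R\geq1/\sigma.
\end{equation}
Indeed, make a Littlewood--Paley decomposition in $z$. Frequencies below $\lambda_0/R$ contribute $O(\lambda_0|w|/R)$ to \Lt{n}. The frequency $2^i\lambda_0/R$ is controlled by a rescaling of \eqref{eq:band} with error $\delta/(10(i+2)^2)$, once $\lambda_0$ is $1/\sigma$ with a bigger constant $C$.

Suppose that \eqref{eq:band} fails, and put $\eps=1/R$ and $F:=G*\psi$. After a translation in $z$, the function $b(y):=M_RF(y\nu)$ is such that $\Theta:=\fint_{-R}^R|b|^2$ has a large mean. Freezing $t$ on intervals of length $R^{-2}$ changes $\Theta$ by $O(1/R)$ and makes it a bounded multiple of an element of $\cC_n$. By \St{n}, for some constant $C'$ the mean stays large when the constraint on $x$ becomes $\sum_jx_j=\gamma(t)+u$, with $u$ uniform in the disc of radius $R^{-C'}$.

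Cut $J$ into intervals $J'$ of length $R^{-1/10}$. On each, approximate $\gamma$ within $R^{-C'-1}$ by a polynomial $\widetilde\gamma$ of bounded degree. Replacing $\gamma$ by $\widetilde\gamma$ in the constraint changes the law of $(x,t)$ by $O(1/R)$. Fix one of the many pairs $(J',u)$ for which $\Theta$ still has a large mean.

Now $\Theta$ is the average of $F(z)\overline{b(\nu\cdot z)}$ over a square with sides parallel to $\theta$ and $\nu$. Cutting it into smaller squares, we find a fixed square $Q$, with side a large multiple of $R$, over which this average is large in modulus for many $(x,t)$. Write $x=g+(\widetilde\gamma(t)+u)e_1$ with $\sum_jg_j=0$. The $j$-th face is a function of $g+\widetilde\gamma(t)(e_1-e_j)$. So Lemma~\ref{lem:pet} applies, with $W$ equal to $\overline{b(\nu\cdot z)}$ times a phase. The variables of the convolution and of the average defining $G$ are included in $z$.

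Consequently, for many $(x,t)$ there are bounded functions $b_1,\ldots,b_r$ such that
\[
\Big|\fint_Qb(\nu(t)\cdot z)\prod_{i=1}^rb_i(\nu(t+h_i)\cdot z)\,dz\Big|
\]
is large. By curvature, $|\nu(t)\cdot\theta(t+h_i)|\geq R^{-1/5}$. Put $R':=R^{7/10}$ and shift $z$ by
\[
\sum_iy_i\,\frac{\theta(t+h_i)}{\nu(t)\cdot\theta(t+h_i)},\qquad|y_i|\leq R'.
\]
The $i$-th factor does not depend on $y_i$, and the argument of $b$ increases by $\sum_iy_i$. After $r$ applications of the Cauchy--Schwarz inequality, $b$ has a large $\textup{U}^r$-norm on many intervals of length comparable to $R'$. Split the average defining $b$ into segments of length $R'$. By the triangle inequality, $\|F(z_1+\cdot)\|_r$, taken at scale $R'$, is large for many $z_1=O(R)$.

Average this over $(J',u)$, replace $\widetilde\gamma$ by $\gamma$ again, and fix $u$ and $z_1$. Since $F*\varphi_{\sqrt{R'}}$ is negligible, we contradict Lemma~\ref{lem:descent}.
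\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induction}(b)]
We may take $G=g_1(x_{\hat1})G'$, where $G'$ is the product of the other factors. Let $F$ be the Littlewood--Paley piece of $G'$ at frequency $\lambda$ in $x_1$. As above, it suffices to rule out that $|\int g_1F\,d\mu_J|$ is large, where $\eps=1/\lambda$. Put $R:=\lambda^\kappa$ with a small $\kappa>0$.

Keep $x_{\hat1}$ fixed and average over shifts of $t$ by at most $R/\lambda$. The resulting arc is within $O(R^2/\lambda^2)$ of a segment, and $F$ is $O(\lambda)$-Lipschitz. So $\Theta:=|M_{R/\lambda}F|^2$, with the average taken in $x_1$, has a large mean. Freeze $t$ on intervals of length $R^{-2}$. For fixed $x_1$, the function $\Theta$ is then a bounded multiple of an element of $\cC_n$ in the remaining variables. If $\kappa$ is small, \St{n} allows us to translate $x_2$ by any $z$ with $|z|\leq R/\lambda$. Since $\mu_J$ is invariant under translation by $z(e_1-e_2)$, we may translate $x_1$ instead. Averaging in $z$ and fixing $x_1$, we contradict \eqref{eq:band}, which was established in part (a).
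\end{proof}

\section{The regularity part: Proof of Proposition~\ref{prop:induction}(c)}\label{sec:regularity}
Suppose that \Tt{n} fails. Then there are an additive $\xi=\sum_ja_j$ and a large set $E$ with
\begin{equation}\label{eq:solution}
1\leq|\xi|\leq2\quad\text{and}\quad|\theta\cdot\xi|\leq\eps\quad\text{on }E.
\end{equation}
Apply Lemma~\ref{lem:doubling}(a) to $\chi(\xi/10)$. The identity
\begin{equation}\label{eq:cube}
\xi(x)=-\sum_{\omega\neq\emptyset}(-1)^{|\omega|}\xi(x^\omega)
\end{equation}
and \eqref{eq:subst} let us assume that all terms are bounded. We call such data a \emph{solution}. A \emph{modification} of it is a refinement of $E$ together with new bounded terms having the same sum on $E$.

We first study regularity in $x_1$, and write $x'=(x_2,\ldots,x_n)$. All scales and tolerances in this section are fixed positive powers of $\eps$, up to factors $\eps^{o(1)}$. Fix $C_0\geq1$ such that \St{n} and \Lt{n-1} hold with $\sigma=\eta^{C_0}$ and a negligible error on intervals of length $\eta$, for each such power $\eta$. The lower order hypotheses will be applied for fixed $x_1$, in the following two forms.

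First, let $Z=\eps^{-O(1)}$ be additive in $x'$, possibly depending on $x_1$ and on independent parameters. Splitting the range of $|Z|$ dyadically, we get from \Tt{n-1}:
\begin{equation}\label{eq:T}
\text{if }|\theta\cdot Z|\lesssim\tau\text{ on a large set, then }|Z|\lesssim\tau\text{ on a large subset of it.}
\end{equation}
Second, let $Y(z,x')$ be additive in $x'$. Its smoothed distribution on a segment is
\[
m(z,y):=\fint_{-R}^R\chi\Big(\frac{Y(z+h\theta,x')-y}{\tau}\Big)\,dh.
\]
Expanding $\chi$ into characters, we get from \Lt{n-1}:
\begin{equation}\label{eq:L}
\sup_y|m(z+w,y)-m(z,y)|\text{ has mean at most }\delta\text{ if }|w|\leq\sigma R.
\end{equation}
The mean is over $(x,t)$ and over $z$ in any disc of radius $R$.

A function $q=\eps^{-O(1)}$ on a square is \emph{quasi-additive} with tolerance $\tau$ if for each $v$ the values
\[
\sum_{i=1}^3\big(q(z_i)-q(z_i')\big),\qquad\text{where }\sum_{i=1}^3(z_i-z_i')=v,
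\]
are covered by moderately many balls of radius $\lesssim\tau$. A function is \emph{of class} $\cP(H,\tau)$ on a set if it is within $\lesssim\tau$ of a polynomial on the intersection of this set with each $H$-cell. It is of class $\cQ(H,\tau)$ if the same holds with a polynomial plus a quasi-additive function. For functions of several variables these notions refer to $x_1$, uniformly in the other variables. Both classes are closed under addition. Let $\Pi f$ denote the polynomial interpolating $f$ at a tuple of nodes.

\begin{lemma}\label{lem:tests}
Let $f$ be a bounded function on an $H$-cell and let $\Omega$ be a large subset of the cell.
\begin{itemize}
\item[(a)] $f$ is of class $\cP(H,\tau)$ on a large subset of $\Omega$ if and only if $|f(z)-\Pi f(z)|\lesssim\tau$ for many $z\in\Omega$ and many tuples of nodes.
\item[(b)] $f$ is of class $\cQ(H,\tau)$ on a large subset of $\Omega$ if and only if the condition in \textup{(a)} holds with $\Delta_wf$ in place of $f$ for many $w=O(H)$.
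\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tests}]
For (a), fix the nodes in one direction and take them in the subset in the other. The ``only if'' part of (b) follows, because $\Delta_wq$ takes moderately many values when $q$ is quasi-additive.

For the converse, rescale to the unit square and write $\approx$ for equality up to $\lesssim\tau$. We prove a more general claim by induction on $D$. \emph{If $f'(z+w)-f(z)\approx Q_w(z)$ on a large set of pairs $(z,z+w)$ with $z\in\Omega$, where $f,f'=\eps^{-O(1)}$ and $\deg Q_w\leq D$, then $f$ is of class $\cQ$ on a large subset of $\Omega$.}

Regard the pairs as a dense bipartite graph. By the Balog--Szemer\'edi--Gowers lemma on paths \cite[Corollary 6.20]{TV06}, there is a large $S\subseteq\Omega$ any two points $a,a+v$ of which are joined by many paths of length six. Such a path gives
\begin{equation}\label{eq:path}
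f(a+v)-f(a)\approx R(a),
\end{equation}
where $R$ is a polynomial of degree at most $D$ depending only on the six increments of the path. Their signed sum is $v$.

Let $D=0$, and consider a sum of boundedly many differences $f(a_i)-f(a_i')$ with points in $S$ and $\sum_i(a_i-a_i')$ prescribed. By \eqref{eq:path}, each of its values is attained, up to $\lesssim\tau$, by a fixed function on a large set of tuples of increments. So there are moderately many values. The square is covered by moderately many translates $z_i+S-S$, and we take $z_0\in S$ to be one of the $z_i$. For each $z$ choose a representation $z=z_i+a-a'$, with $i=0$ and $a'=z_0$ if $z\in S$. Then $q(z):=f(a)-f(a')$ is quasi-additive and equals $f-f(z_0)$ on $S$.

Let $D\geq1$. The set $S$ contains many parallelograms $a,a+v,a+v',a+v+v'$. Apply \eqref{eq:path} to the four sides and fix five of the increments for each side. We obtain polynomials such that
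\[
U_v(a)+V'_{v'}(a+v)\approx U'_{v'}(a)+V_v(a+v')
\]
for many $(a,v,v')$, where $V_v$ matches $\Delta_vf$ at the point $a+v'$. For many $(v,v')$ this holds coefficientwise. Let a star denote the homogeneous part of degree $D$. Comparing the parts of degree $D-1$, we see that $\partial_{v'}V_v^*-\partial_vV'^*_{v'}$ is approximately a function of $v$ plus a function of $v'$. Fix three well-separated, non-collinear values of $v'$ and subtract. It follows that $V_v^*\approx c+\Gamma(v)$ for many $v$, where $c$ is a fixed form and $\Gamma$ is linear. For these $v$ we have $\Delta_vf(a)\approx V_v(a)$ for many $a\in S$.

Next we show that $\Gamma$ is nearly a gradient. Take $D-1$ differences in $a$, with steps $h_i$. For many choices of the steps we get $F_1(a)+F_2(v)+F_3(a+v)\approx\beta(v,a)$ for many $(a,v)$, with the bilinear form $\beta(v,a):=\partial_{h_1}\cdots\partial_{h_{D-1}}\Gamma(v)(a)$. As in \cite{GT08}, subtract two copies $v,v'$ with the same $a$ and fix $a+v+v'$. Then $\beta(v,v')-\beta(v',v)$ is approximately a function of $v$ plus a function of $v'$ on a large set. Differencing in both variables shows that this antisymmetric form is $\lesssim\tau$. This holds for many steps, hence for all, so $\Gamma(v)\approx\partial_vP$ for a form $P$ of degree $D+1$. The pair consisting of $f-P+c$ and $f-P$ satisfies the hypothesis of the claim with degree $D-1$.
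\end{proof}

Suppose that $f$ is additive and $\cK$ is one of our classes. Average $\chi((f-\Pi f)/\tau')$ over the nodes in the cell of $x_1$, with a suitable $\tau'\lesssim\tau$; for the class $\cQ$ use $\Delta_wf$ and average over $w$ too. This defines a nonnegative \emph{test} $\Psi_f\in\cC_n$. By Lemma~\ref{lem:tests}, $f$ is of class $\cK$ on a large subset of a given set if and only if $\Psi_f$ is large on a large subset of that set.

A solution \emph{has property} $\cK$ if there are sets $B_2,\ldots,B_n$ of faces such that $a_j$ is of class $\cK$ on $B_j$ and $E$ lies over
\[
B:=\{x:x_{\hat\jmath}\in B_j\text{ for }2\leq j\leq n\}.
\]
When several properties are present we use common sets $B_j$. The \emph{thick space} consists of the triples $(x,t,u)$, where $(x,t)$ has law $\mu_J$ and $u$ is uniform in a disc of radius $\rho$. Here $\rho$ is a power of $\eps$ exceeding the scales in question by a power. Functions are evaluated at $x+ue_1$ and regarded, for fixed $(x,t)$, as functions of $u$.

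Regularity will be found in the thick space, at points unrelated to $E$. The next lemma brings it back to $E$.

\begin{lemma}\label{lem:modify}
Suppose that a solution has properties $\cK_1,\ldots,\cK_r$, and let $\cK$ be another class. Assume that for every modification with these properties, and every admissible choice of $B$, the function $\xi$ is of class $\cK$ on a large subset of a thick space lying over $B$. Then some modification has all of the properties $\cK_1,\ldots,\cK_r,\cK$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:modify}]
We treat $m=2,\ldots,n$ in turn, assuming that $a_j$ is already of class $\cK$ on $B_j$ for $2\leq j<m$. Discard from $B_m$ and $E$ the faces over which $E$ has too small a conditional probability. By hypothesis, $\xi':=a_m+\cdots+a_n$ is of class $\cK$ on a large subset of a thick space over $B$. Thus $\Phi:=\one_B\Psi_{\xi'}\in\cC_n$ has a large mean there, and by \St{n} also with respect to $\mu_J$.

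Apply Lemma~\ref{lem:doubling}(a) to the set where $\Phi$ is large, obtaining a set $E^*$ and maps $y_j$. For $\omega\subseteq\{m+1,\ldots,n\}$ use \eqref{eq:subst} to regard $\xi'(x^{\omega\cup\{m\}})$ on $E^*$ as a function $f_\omega$ of the $m$-th face. The $m$-th faces of $E^*$ form a large set. On it the tests of all $f_\omega$ are large, and the $m$-th faces of all $x^\omega$ belong to $B_m$. Hence on a large subset $B_m'\subseteq B_m$ of it each $f_\omega$ is of class $\cK$. The terms $a_{m+1},\ldots,a_n$ cancel in the alternating sum, so
\[
a_m':=\sum_\omega(-1)^{|\omega|}a_m(x^\omega)=\sum_\omega(-1)^{|\omega|}f_\omega
\]
is of class $\cK$ on $B_m'$.

By the initial discarding, the part of $E$ over $B_m'$ is large. Refine it so that \eqref{eq:subst} applies. Each $a_m(x^\omega)$ with $\omega\neq\emptyset$ is then a function of the $j$-th face for $j=\min\omega>m$. We replace $a_m$ by $a_m'$ and compensate by subtracting the new summands from the corresponding $a_j$. The old properties survive. Indeed, the faces of $x^\omega$ lie in $B_m$, the variable $x_1$ has not been replaced, and the cells in \eqref{eq:subst} are unions of cells of all the scales involved.
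\end{proof}

The starting regularity is H\"older continuity with exponent $\beta_0:=1/(C_0+1)$.

\begin{lemma}\label{lem:holder}
If $H\geq\eps$, then every solution satisfies the assumption of Lemma~\ref{lem:modify} with $\cK=\cP(H,H^{\beta_0})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:holder}]
Put $\eta:=H^{\beta_0}$ and freeze $\theta$ to $\theta_0$ on intervals of length $\eta$. For a suitable constant $C$, the function $\one_B\chi(\theta_0\cdot\xi/(C\eta))$ has a large mean. By \St{n} we have $|\theta\cdot\xi|\lesssim\eta$ on a large subset, over $B$, of the thick space of radius $\eta^{C_0}$. This subset contains many pairs $u,u+v$ in a common $H$-cell. The difference $\xi(u+v)-\xi(u)$ does not involve $a_1$, so it is additive in $x'$. By \eqref{eq:T} it is $\lesssim\eta$ for many such pairs. Now fix one point of the pair in each cell.
\end{proof}

Let $\beta_1:=m_0+1$, with $m_0$ from Lemma~\ref{lem:jets}. Take $\beta_0\leq\beta\leq\beta_1$, a scale $H\geq\eps^{1/(\beta_1+1)}$, and a small $\kappa>0$. Define
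\begin{gather*}
\eta:=H^\kappa,\qquad\tau:=\eta H^\beta,\qquad H_1:=H\eta^{-C_0-2},\qquad H_2:=H\eta^{1/\beta_0},\\
H_3:=H_2\tau/H_1^\beta,\qquad\eta_1:=\eta H_3/H_1,\qquad\rho:=\eta_1^{C_0}.
\end{gather*}
Then $H_2^\beta\leq\tau$, $\eta_1H_1^\beta\leq\tau$, and $\eta_1=\eta^{O(1)}$. We fix $\kappa$, depending only on $C_0$ and $\beta_1$, so that $H_1\leq\eta\rho$ and $H^2\leq H_2\leq H_1\leq H^{1/2}$. It is important that $\kappa$ does not depend on the degrees of the polynomials, which grow along the iteration.

In the next three lemmas the solution has the properties $\cP(h,h^\beta)$ for $h=H_1,H,H_2$. We write $P_j^h$ for the corresponding piecewise polynomial approximation to $a_j$.

\begin{lemma}\label{lem:lines}
There is a large subset $\Omega$ of the thick space of radius $\rho$, lying over $B$, with the following property. For fixed $(x,t)$, on the intersection of $\Omega$ with any line of direction $\theta$ and any $H_1$-cell, the function $\theta\cdot\xi$ is within $\lesssim\tau$ of a polynomial.
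\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
Discard the $H_1$-cells and $H_2$-cells in which $B_j$ has too small a density; $E$ stays large. On the remaining cells, $P_j^{H_1}\lesssim1$ and $P_j^{H_2}-P_j^{H_1}\lesssim H_1^\beta$. The latter difference therefore varies by $\lesssim\tau$ on each $H_3$-cell. Let $r_j$ be its value at the corner of the $H_3$-cell, and zero on discarded cells. The additive function $r:=\sum_{j\geq2}r_j$ is $\lesssim H_1^\beta$ everywhere and constant on $H_3$-cells. On $B$ we have
\begin{equation}\label{eq:split}
\Big|\xi-a_1-\sum_{j\geq2}P_j^{H_1}-r\Big|\lesssim\tau.
\end{equation}

Fix $x'$ and an $H_1$-cell. By \eqref{eq:solution}, \eqref{eq:split}, and Taylor's formula, $\theta\cdot r$ agrees on $E$, up to $\lesssim\tau$, with a polynomial in $t$ of bounded degree. Hence for many $(x,t)\in E$ and many tuples of nodes $|h_i|\leq H_1$ we have
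\[
\Big|\theta\cdot r(x)-\sum_ic_i(h)\,\theta\cdot r\big(x+(\gamma(t+h_i)-\gamma(t))e_1\big)\Big|\lesssim\tau,
\]
where $c_i(h)$ are the Lagrange coefficients for the value at $0$.

Freeze $\theta$ to $\theta_0$ on intervals of length $\eta_1$. Replacing $\gamma(t+h_i)-\gamma(t)$ by $h_i\theta_0$ moves the point by $O(\eta H_3)$, so outside a negligible set it stays in the same $H_3$-cell. For fixed nodes, the expression inside the absolute value has now become additive. Apply $\chi$ to it at a scale $\lesssim\tau$, average over the nodes, and multiply by $\one_B$. We get an element of $\cC_n$ with a large mean, and \St{n} transfers this to the thick space. There we unfreeze $\theta$ in the same way. Finally, on each line and in each $H_1$-cell we fix the most popular positions of the nodes, and use \eqref{eq:split} again.
\end{proof}

\begin{lemma}\label{lem:quasi}
The function $\xi$ is of class $\cQ(H,\tau)$ on a large subset of $\Omega$.
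\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:quasi}]
For a tuple $v$ of vectors $v_i=O(H)$ put $\Lambda_vf(u):=f(u)-\Pi f(u)$, with nodes $u+v_i$. The degree of interpolation is that of the $P_j^H$, and $\Lambda_v$ commutes with translations. Let $\Omega_v$ be the set where $u$ and all $u+v_i$ belong to $\Omega$ and to a common $H$-cell. It is large for many $v$. On $\Omega_v$ we have $\Lambda_v\xi=\Lambda_vr^*$, where
\[
r^*:=\sum_{j\geq2}(a_j-P_j^H)\one_{B_j}
\]
is additive in $x'$ and $\lesssim H^\beta$ everywhere. Freeze $\theta$ to $\theta_0$ on intervals of length $\eta$, and put $Y:=\theta_0\cdot\Lambda_vr^*$.

By Lemma~\ref{lem:lines}, along each line of direction $\theta$ in an $H_1$-cell, $Y$ is within $\lesssim\tau$ of a polynomial on $\Omega_v$. We keep only those lines on which $\Omega_v$ has large density. On them the polynomial is $\lesssim H^\beta$, so it varies by $\lesssim\tau$ over distances $R:=\eta H_1$. Thus, with a tolerance $\lesssim\tau$ in the definition of $m$, the number $m(u,Y(u))$ is large on a large subset of $\Omega_v$.

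Since $\eta^{C_0}R\geq2H$, estimate \eqref{eq:L} shows that $m(u,\cdot)$ and $m(u',\cdot)$ are uniformly close for all but a negligible set of pairs in a common $H$-cell. For a typical $u'$, the set where $m(u',\cdot)$ is large is covered by moderately many intervals of length $\lesssim\tau$. So on a large subset of $\Omega_v$ the function $Y$ takes moderately many values in each $H$-cell, up to $\lesssim\tau$. Consequently there are many pairs $u,u+w\in\Omega_v$ in a common cell with $|\theta\cdot\Delta_w\Lambda_vr^*(u)|\lesssim\tau$. By \eqref{eq:T}, many of them satisfy $|\Lambda_v\Delta_w\xi(u)|\lesssim\tau$. Lemma~\ref{lem:tests}(b) completes the proof.
\end{proof}

It remains to remove the quasi-additive part. Such functions need not be close to linear ones, as the fractional part of a linear form shows.

\begin{lemma}\label{lem:linear}
Suppose that the solution also has property $\cQ(H,\tau)$. Then $\xi$ is of class $\cP(H',\tau)$ on a large subset of $\Omega$, where $H':=H^{1+\kappa/(4\beta_1)}$.
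\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
On $B$ we have $\xi=P+q$ up to $\lesssim\tau$, where $P$ is a polynomial on each $H$-cell and $q$ is the sum of the quasi-additive parts of $a_2,\ldots,a_n$. Thus $q$ is additive in $x'$ and quasi-additive on each \emph{entire} cell. Rescale the cell to $[0,1]^2$, and write $\approx$ for equality up to $\lesssim\tau$. We keep only those $(x,t)$ and cells in which $\Omega$ has large density.

On some line of direction $\theta$, the function $\theta\cdot q$ is close to a polynomial on a large set $S$. The second differences of this polynomial take moderately many values on the additive quadruples of $S$. One of them is taken on a large set, so the polynomial is approximately affine, say with slope $c$. Put $\phi(u):=\theta\cdot q(u)-c\,\theta\cdot u$. Moderately many translates of $S-S$ cover any bounded segment of $\R\theta$. By quasi-additivity there is therefore a set $\Sigma\subset\R$ of moderate size such that
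\begin{equation}\label{eq:few}
\begin{gathered}
\phi(u_1)+\phi(u_2)-\phi(u_3)-\phi(u_4)\text{ is within }\tau_1\text{ of }\Sigma\\
\text{whenever }u_1+u_2-u_3-u_4\in\R\theta,
\end{gathered}
\end{equation}
where $\tau_1\lesssim\tau$.

For an integer $1\leq N\leq|\Sigma|^2+1$ consider
\[
Y(u):=q(Nu)-Nq(u),\qquad u\in[0,1/N]^2.
\]
Build $Nu$ from $u$ by $O(\log N)$ additions, as is done for sums of dilates \cite{Buk08}. This shows that $Y$ takes moderately many values, up to an error $\tau_2\lesssim\tau$. We may assume $\tau_2\geq N\tau_1$ for all these $N$. For $a,b\in\Sigma$ with $|a|>200\tau_2$, at most one $N$ satisfies $|Na-b|\leq100\tau_2$. So we can choose $N$ such that
\begin{equation}\label{eq:N}
a,b\in\Sigma\text{ and }|Na-b|\leq100\tau_2\quad\text{imply}\quad|a|\leq200\tau_2.
\end{equation}
After passing to a large subset, $N$ is the same for all $(x,t)$ and all cells.

Now $Y$ is additive in $x'$ and does not depend on $t$. Apply \eqref{eq:L} to it on the whole of $J$, with tolerance $2\tau_2$ and $R=1/(10N)$. On every segment, $m(z,y_0)$ is large for some $y_0$. Hence, for most of our $(x,t)$ and cells, there are $y_0$ and an interval $I_0$ of length $\eps^{o(1)}$ with the following property. For $y$ in a subset $I_1\subseteq I_0$ of relative measure $0.99$, the line $\nu\cdot u=y$ contains a point $u(y)$ with $|Y(u(y))-y_0|\leq3\tau_2$.

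Let $y_1+y_2=y_3+y_4$ in $I_1$, and let $a\in\Sigma$ be the value given by \eqref{eq:few} for the points $u(y_i)$. The expression in \eqref{eq:few} for the points $Nu(y_i)$ is within $13\tau_2$ of $Na$, and it is also close to $\Sigma$. By \eqref{eq:N}, $a\approx0$. So $y\mapsto\phi(u(y))$ approximately respects \emph{all} additive quadruples in $I_1$. Its increments thus define a bounded, approximately additive function on the full interval $[-|I_0|/10,|I_0|/10]$. Such a function is within $\lesssim\tau$ of a linear one: subtract the linear function matching it at an endpoint, extend periodically, and use doubling.

If $|\nu\cdot(u-u')|\leq|I_0|/10$, choose $y,y'\in I_1$ with $y-y'=\nu\cdot(u-u')$ and apply \eqref{eq:few} to $u,u(y'),u',u(y)$. It follows that on each $H'$-cell, $\theta\cdot q$ is approximately an affine function plus a function with moderately many values. Hence $\Omega$ contains many configurations $u,u+v_i$ in a common $H'$-cell with $|\theta\cdot\Lambda_vq(u)|\lesssim\tau$. Here we take the degree of interpolation to be at least $1$ and at least that of $P$. By \eqref{eq:T} we get $|\Lambda_v\xi(u)|\lesssim\tau$ for many of them, and Lemma~\ref{lem:tests}(a) applies.
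\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:induction}(c)]
Call $\beta$ \emph{attainable} if there is $a_0>0$ with the following property. For every finite set of scales $H=\eps^a$ with $0<a\leq a_0$, every solution has a modification with all the properties $\cP(H,H^\beta)$. By Lemmas~\ref{lem:modify} and \ref{lem:holder}, $\beta_0$ is attainable.

Let $\beta\leq\beta_1$ be attainable. Given finitely many scales $H'$, first secure the three properties required above for each of them. Then, for one $H'$ at a time, apply Lemma~\ref{lem:modify} twice, with Lemma~\ref{lem:quasi} and with Lemma~\ref{lem:linear}. Since $\tau\leq(H')^{\beta+\kappa/4}$, the exponent $\beta+\kappa/4$ is attainable. After boundedly many steps we reach $\beta_1$.

The same argument applies to each variable. So, for a suitable $H$ and a refined $E$, there are additive functions $\xi_1,\ldots,\xi_n$ within $\lesssim H^{\beta_1}$ of $\xi$ on $E$, such that $\xi_j$ is a polynomial in $x_j$ on every $H$-cell. Apply Lemma~\ref{lem:doubling}(a) to a product of tent functions of $\xi-\xi_j$. By \eqref{eq:cube} and \eqref{eq:subst}, $\xi$ becomes on $E$ a bounded sum of functions of faces. Each of them is, on the faces of $E$, within $\lesssim H^{\beta_1}$ of a polynomial in every variable separately, cell by cell.

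A function with this property on a large subset of a product of cells is close to a single polynomial on a large subset of that set. To see this, fix interpolation nodes in the last variable and use induction on the number of variables. Apply this to one function at a time, each time within the faces over which $E$ has large conditional probability. We obtain a product of $H$-cells and an additive polynomial $P\lesssim1$ with $|\xi-P|\lesssim H^{\beta_1}$ on a subset of $E$ of large relative measure.

By \eqref{eq:solution}, the function $\theta(t)\cdot P(g+\gamma(t)e_1)$ is $\lesssim H^{\beta_1}$ on a large subset of a cube of side $O(H)$ in the variables $(g,t)$. Replacing it by a Taylor polynomial of sufficiently high degree and using the Remez inequality, we see that its derivatives of order at most $m_0$ are $\lesssim H^{\beta_1-m_0}=H$ there. Lemma~\ref{lem:jets} gives $|P|\lesssim H$, which contradicts $|\xi|\geq1$.
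\end{proof}

\section{The combinatorial part: Proof of Theorems~\ref{thm:curves} and \ref{thm:main}}\label{sec:comb}
Let $A\subseteq(\R^d)^{k-1}$ have density at least $\delta>0$ in cubes $Q_N$ whose sides tend to infinity. For $s\in\R^2$ put
\[
F_N(s):=\fint_{Q_N}\one_A(x)\prod_{j=1}^{k-1}\one_A(x+\iota(s)e_j)\,dx.
\]
In place of the singular integral estimate of \cite{DKR18}, we use Austin's convergence theorem \cite{Aus10}. It states that for commuting probability-preserving $\Z^2$-actions $T_j$ and bounded functions $f_j$, the averages of $\prod_jf_j\circ T_j^m$ over $m$ in any sequence of squares with growing sides converge in $\textup{L}^2$, to a limit independent of the squares.

\begin{proposition}\label{prop:smoothcount}
After passing to a subsequence of the cubes, there is $c>0$ such that for each continuous compactly supported $\omega\colon\R^2\to\R$ we have
\[
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\Big|\int F_N(\lambda s)\omega(s)\,ds-c\int\omega\Big|=0.
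\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:smoothcount}]
Choose $(x,s_0)$ uniformly in $Q_N\times[0,1)^2$ and set $e_0:=0$. Consider the array of values $\one_A(x+\iota(s_0)e_j+\sum_i\iota(m_i)e_i)$, indexed by $0\leq j<k$ and $m_i\in\Z^2$. Along a subsequence its law converges to a shift-invariant measure. Therefore
\[
F(m):=\lim_{N\to\infty}\int_{[0,1)^2}F_N(m+s_0)\,ds_0=\int f_0\prod_{j=1}^{k-1}f_j\circ T_j^m
\]
for the coordinate functions $f_j$ and the shifts $T_j$. By Austin's theorem, the averages of $F$ over all growing squares have a common limit $c$. Approximating $\omega$ by step functions gives the stated limit.

By the theorem of Furstenberg and Katznelson \cite{FK78}, there is $M$ such that every subset of $\{1,\ldots,M\}^{k-1}$ of density $\delta/4$ contains a corner with a positive side. For bounded $s$ and large $N$, the grid of points $x+\sum_ji_j\iota(s)e_j$ with $1\leq i_j\leq M$ meets $A$ in such a subset for at least a proportion $\delta/4$ of all $x\in Q_N$. Hence
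\[
\sum_{m=1}^MF_N(ms)\geq\frac{\delta}{4M^{k-1}}-o(1).
\]
Averaging over $s\in[0,\lambda]^2$ gives $Mc\geq\delta/(4M^{k-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Take $I$ as in Theorem~\ref{thm:smoothing}. In the definition of $F_N$ we may additionally average over translations of $x$ by $\lambda\sum_j\iota(y_j)e_j$, $y\in[0,1]^{2(k-1)}$, at a cost $o(1)$ as $N\to\infty$. Apply Theorem~\ref{thm:smoothing} in $y$ for each $x$. We find $\rho>0$, independent of $\lambda$, such that
\[
\Big|\fint_IF_N\big(\lambda(\gamma(t)+u)\big)\,dt-\fint_IF_N(\lambda\gamma(t))\,dt\Big|\leq\frac c4+o(1)\quad\text{for }|u|\leq\rho.
\]
Average over $u$ with a continuous probability density, and apply Proposition~\ref{prop:smoothcount} to the resulting density of $\gamma(t)+u$. For every large $\lambda$ and some $N$ we get $\fint_IF_N(\lambda\gamma(t))\,dt\geq c/2$, so the required corner exists.
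\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $p$ is not one of the exceptional fractions, let $\iota(s):=(s_1,s_2,0,\ldots,0)$. Otherwise let
\[
\iota(s):=(s_1,s_1+c_2s_2,\ldots,s_1+c_ds_2),
\]
with rapidly increasing $c_i>0$. In the open positive quadrant, the equation $\|\iota(s)\|_{\ell^p}=1$ reads $s_1^p+\Psi(s)=1$ and defines a curve $\gamma$ which is not a line. By Theorem~\ref{thm:curves}, it suffices to show that $\gamma$ is not $(k-1)$-resonant. A resonance $\Xi=(\Xi_1,\Xi_2)$ satisfies
\begin{equation}\label{eq:res}
\Xi_1\,\partial_2\Psi-\Xi_2\,\partial_1\Psi=p\,s_1^{p-1}\,\Xi_2
\end{equation}
on $\gamma$ and on all of its analytic continuations.

Suppose that $p$ is irrational, so that $\Psi=s_2^p$. Then \eqref{eq:res} says that $\Xi_1s_1s_2^{p-1}=\Xi_2w$, where $w=s_1^p$ and $s_2=(1-w)^{1/p}$. Continuing a small $s_1$ around $0$ moves $w$ through a dense subset of a circle. So the identity holds with $s_1$ and $w$ independent, that is, $\Xi_1s_1/s_2+\Xi_2=\Xi_2s_2^{-p}$ on an open subset of $\C^2$. Continuing $s_2$ around $0$ gives $\Xi_2=0$, and then $\Xi_1=0$.

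Now let $p=a/b$ in lowest terms. The curve is algebraic and not a line, so the functions $e^{\alpha\cdot\gamma}$ with distinct $\alpha$ are linearly independent over the algebraic functions. We may thus assume that $\Xi$ is a nonzero polynomial of degree at most $k-2$.

Let $S$ be the set of $s^*\neq0$ such that some continuation of $\gamma$ passes through $(0,s^*)$ with a holomorphic branch of $\Psi$. At such a point $\partial_2\Psi\neq0$, by homogeneity. The curve is parametrized there by $u$, with $s_1=u^b$ and $s_1^p=u^a$, and $s_2$ is a power series in $u^b$ and $u^a$. In the non-exceptional case $S$ contains all $a$-th roots of unity, because the Fermat curve $u^a+v^a=1$ is irreducible. In the exceptional case put $y=s_1/s_2$, so that
\[
s_2=\Big(y^p+\sum_{i\geq2}(y+c_i)^p\Big)^{-1/p}.
\]
Loops around the points $-c_i$ multiply the summands by arbitrary $b$-th roots of unity $\omega_i$. Take $\omega_d=1$ and $\omega_i\in\{1,e(1/b)\}$ for $i<d$. The numbers $|\sum_i\omega_ic_i^p|$ are then distinct and nonzero, so $|S|\geq2^{d-2}\geq2k$.

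A nonzero polynomial vanishing on the curve has degree at least $|S|$, as we see by dividing out the powers of $s_1$ and setting $s_1=0$. In all cases $|S|>k-2$, so neither $\Xi_1$ nor $\Xi_2$ is zero. Write $\Xi_1=s_1^iX_1$ and $\Xi_2=s_1^jX_2$, where $s_1$ divides neither $X_1$ nor $X_2$.

If $b=1$, then $a\geq k$ and \eqref{eq:res} shows that $\Xi_1$ vanishes to order $a-1>i$ at each of our points. So $X_1(0,\cdot)$ vanishes on $S$, which is impossible.

If $b\geq2$, then $|S|>2k-4$, so $X_1X_2\neq0$ at one of our points. The right-hand side of \eqref{eq:res} has order $bj+a-b$ in $u$ there, and this number is not divisible by $b$. If $i<j$, the left-hand side has order $bi$. If $i\geq j$, it is $u^{bj}$ times a power series in $u^b$ and $u^a$, and such a series has no term $u^{a-b}$. Both cases are contradictory.
\end{proof}

\section{Remarks on possible generalizations}\label{sec:remarks}
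Some exceptional fractions cannot be avoided by an argument of this type. For $p=3/2$ the positive arc of the unit circle lies in the zero set of
\[
P(s)=(1-s_1^3-s_2^3)^2-4s_1^3s_2^3.
\]
If $k\geq7$, every monomial of $P(x_1+\cdots+x_k)$ omits a variable. So $e(\lambda P(x_1+\cdots+x_k))$ belongs to $\cC_k$ for all $\lambda$, and the conclusion of Theorem~\ref{thm:smoothing} fails. This does not disprove the density theorem in the plane, since different dilates of the arc lie on different sextics. We do not know whether Theorem~\ref{thm:main} holds with $d=2$ for all exceptional exponents. A proof would have to use several dilates at once.

The exponentials in \eqref{eq:exppoly} are also needed. For $x,y\in\R^2$ let $f(x,y):=e(\lambda e^{x_1+y_2})$. Then
\[
\overline{f(x,y)}\,f(x+s,y)\,f(x,y+s)=e\big(\lambda e^{x_1+y_2}(e^{s_1}+e^{s_2}-1)\big),
\]
so smoothing fails for three-element corners along the transcendental curve $e^{s_1}+e^{s_2}=1$. We do not claim that every resonant curve gives such a failure, because the field $\Xi$ is not required to be a gradient.

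Finally, the polynomial dependence on $\delta$ is lost in Lemma~\ref{lem:linear}, where the number of values of $q(Nu)-Nq(u)$ is only bounded quasi-polynomially. It would be interesting to know whether Theorem~\ref{thm:smoothing} holds with a power of $|u|$.

\begin{thebibliography}{99}

\bibitem{Aus10} T. Austin, \emph{On the norm convergence of non-conventional ergodic averages}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 321--338.

\bibitem{Ber87} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 337--349.

\bibitem{Bou86} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. \textbf{54} (1986), 307--316.

\bibitem{Buk08} B. Bukh, \emph{Sums of dilates}, Combin. Probab. Comput. \textbf{17} (2008), 627--639.

\bibitem{Chr20} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.

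\bibitem{CDR21} M. Christ, P. Durcik, J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. \textbf{390} (2021), 107863.

\bibitem{CMP17} B. Cook, \'A. Magyar, M. Pramanik, \emph{A Roth-type theorem for dense subsets of $\R^d$}, Bull. Lond. Math. Soc. \textbf{49} (2017), 676--689.

\bibitem{DK22} P. Durcik, V. Kova\v{c}, \emph{A Szemer\'edi-type theorem for subsets of the unit cube}, Anal. PDE \textbf{15} (2022), 507--549.

\bibitem{DKR18} P. Durcik, V. Kova\v{c}, L. Rimani\'{c}, \emph{On side lengths of corners in positive density subsets of the Euclidean space}, Int. Math. Res. Not. IMRN (2018), no. 22, 6844--6869.

\bibitem{FM86} K. J. Falconer, J. M. Marstrand, \emph{Plane sets with positive density at infinity contain all large distances}, Bull. London Math. Soc. \textbf{18} (1986), 471--474.

\bibitem{FK25} N. Frantzikinakis, B. Kuca, \emph{Ergodic averages for sparse corners}, preprint, 2025.

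\bibitem{FK78} H. Furstenberg, Y. Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. \textbf{34} (1978), 275--291.

\bibitem{FKW90} H. Furstenberg, Y. Katznelson, B. Weiss, \emph{Ergodic theory and configurations in sets of positive density}, Mathematics of Ramsey theory, Springer, 1990, 184--198.

\bibitem{GT08} B. Green, T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. \textbf{51} (2008), 73--153.

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

\bibitem{KKL} N. Kravitz, B. Kuca, J. Leng, \emph{Corners with polynomial side length}, preprint, 2024.

\bibitem{Pel19} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. \textbf{168} (2019), 749--774.

\bibitem{TV06} T. Tao, V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

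\end{thebibliography}

\end{document}
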